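\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\im}{\mathrm{i}}
\newcommand{\tth}{\mathtt{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\vt}{\vartheta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
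\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Nonlinear stability of hydroelastic Stokes waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an elastic cover can make a periodic water wave nonlinearly
stable. Small hydroelastic Stokes waves that travel near the minimum phase
speed and have negative Benjamin--Feir index are stable under localized
perturbations of small energy, and under subharmonic perturbations uniformly
in the period, up to a slowly varying phase. This includes the usual
flexural--gravity model on deep water. The bound is independent of time and
holds as long as the solution exists. In two dimensions it needs no further
assumption, and in three dimensions it needs only a bound on the slope. For a
linear plate with mass and rotary inertia we also prove global existence in two
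dimensions, so that stability holds unconditionally for all time. These results
follow from a criterion valid at any amplitude, whose threshold we determine
for small waves. We also find an open set of parameters for which small Stokes
waves are spectrally stable under all three-dimensional perturbations.
\end{abstract}

\tableofcontents

\section{Introduction}

A floating ice sheet or elastic plate adds a fourth-order restoring force to
gravity \cite{To,PT}. The phase speed of linear waves then has a positive
minimum. This paper is about the periodic waves that travel near this speed.

On uncovered water, the rigorous theory of periodic waves is largely a theory of
instability. The Benjamin--Feir instability \cite{BF} was proved by
\cite[Bridges--Mielke]{BrM} and \cite[Nguyen--Strauss]{NS}, and its spectrum was
described by \cite[Berti--Maspero--Ventura]{BMV1,BMV3}. Small gravity waves also
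have high-frequency instabilities \cite{HY,BCMV}, transverse instabilities
\cite{CNS,JRSY,BMR}, and nonlinear instabilities \cite{ChSu}. Surface tension
can produce spectral stability under longitudinal perturbations
\cite[Sun--Wahl\'en]{SW}, but it brings transverse instabilities of its own
\cite{HTW}.

For hydroelastic waves, \cite[Hsiao--Li--Zhang--Zhu]{HLZZ} computed the four
Bloch eigenvalues near the origin in finite depth; the deep-water case is
treated in \cite{HLZZ2}. They found an explicit index
$\operatorname{Ind}(\tth,\kappa,b)$, depending on depth, tension and rigidity,
whose positivity gives instability. Nonlinear modulational instability in deep
water was proved by \cite[Wan--Yang]{WY}. When $\operatorname{Ind}<0$ the four
eigenvalues stay on the imaginary axis. This does not decide whether the wave is
stable, since it leaves open the rest of the spectrum, transverse perturbations,
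and the nonlinear evolution. To our knowledge, no periodic traveling wave of the
free-surface Euler equations was known to be nonlinearly stable under localized
perturbations, or spectrally stable under all three-dimensional ones. We show
that there are hydroelastic waves with both properties.

\paragraph{Main results and the stable region.}
We normalize gravity and the wavenumber of the wave to $1$. The parameters are
$\fp=(\tth,\kappa,b)\in(0,\infty]\times\R\times(0,\infty)$. The linear phase
speed $\sv(k)$ is given by
\[
 \sv(k)^2=\frac{(1+\kappa k^2+bk^4)\tanh(\tth k)}{k},\qquad
 c_0:=\sv(1),\quad \sv':=\sv'(1),\quad \sv'':=\sv''(1).
\]
The \emph{slowest-wave surface} $\fS$ is the set of $\fp$ such that $\sv^2$ has
a positive global minimum, attained only at $k=1$, with $\sv''>0$ and
$c_0^2<\tth$. We treat the geometrically nonlinear plate of \cite{To,PT,HLZZ},
labeled $\mathsf n=1$, and the linear plate, labeled $\mathsf n=0$. Put
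\[
 \ff:=\coth\tth,\qquad a_1:=\tfrac14c_0^2(\ff^2-1),\qquad a_2:=\tfrac12c_0\ff,
 \qquad D_2:=1+4\kappa+16b-c_0^2(\ff+\ff^{-1}),
\]
and define
\begin{equation}\label{Gamma}
\begin{aligned}
 \Gamma_{\rm per}&:=\frac{c_0^2\ff(2-\ff^2)}{16}-\mathsf n\,\frac{3\kappa+10b}{64}
 -\frac{c_0^4(3\ff^2-1)^2}{64D_2}-\frac{a_1^2}{2},\\
 \Gamma&:=\Gamma_{\rm per}-\frac{(a_2+c_0a_1)^2}{2(\tth-c_0^2)},
 \qquad\qquad \Lambda:=\frac{4\Gamma\sv''}{\ff c_0}.
\end{aligned}
\end{equation}
For $\tth=\infty$ we have $\ff=1$ and $\Gamma=\Gamma_{\rm per}$. Our results are
the following.
\begin{enumerate}
\item A wave of any amplitude is nonlinearly stable if the Hessian of its energy
in the moving frame is positive on every Bloch fiber, apart from the translation
mode (Theorem~\ref{thmA}).
\item Near a point of $\fS$ with $\Gamma>0$, the wave of small amplitude $\e$ has
this property in the wedge $(\sv')^2<\Lambda\e^2$, in two and three dimensions.
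The constant $\Lambda$ is sharp. In a full neighborhood of the point, all small
waves are spectrally stable in three dimensions (Theorem~\ref{thmB}).
\item For a linear plate with inertia in two dimensions, the perturbed solutions
exist and stay close to the wave for all time (Theorem~\ref{thmC}).
\end{enumerate}
The hypothesis $\Gamma>0$ holds for the standard model of sea ice. If
$\kappa=0$ and $178\le\tth\le\infty$, there is $b$ with $\fp\in\fS$ and
$\Gamma>0$, for both plates (Appendix~\ref{appB}). In deep water $b=1/3$, and
$\Gamma=1/1056$ for $\mathsf n=1$, $\Gamma=7/132$ for $\mathsf n=0$. Bending is
essential: at the slowest gravity--capillary wave on deep water,
\eqref{Gamma} gives $\Gamma=-11/64$.

In the notation of \cite{HLZZ} one has $\breve{\mathtt c}_{\tth,\kappa,b}=-2\sv'$.
On $\fS$, substitution in their formulas gives $\mathsf e_{22}=-4\sv''$ and
$\mathsf e_{\rm WB}=8\Gamma/(\ff c_0)$, hence $\operatorname{Ind}=-64\Lambda$.
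The wedge is therefore
\[
 16\,\breve{\mathtt c}_{\tth,\kappa,b}^{\,2}+\e^2\operatorname{Ind}(\tth,\kappa,b)<0 .
\]
So on $\fS$ a positive index gives instability by \cite{HLZZ}, and a negative
index gives nonlinear stability. Our proofs do not use this identification.

We do not prove global regularity for the massless plate. For that model
Theorem~\ref{thmA} is an a priori estimate, as is usual for Lyapunov stability
of water waves; see \cite{AS} for the local theory. Outside the wedge we prove
only spectral stability.

\paragraph{Ideas of the proof and relation to earlier work.}
Energy and momentum have been used to prove conditional stability of solitary
waves \cite{Mi02,Bu,GHW}, and to study periodic waves under perturbations of the
same period \cite{CoS,BB}. On the line or the plane, the Hessian at a periodic
wave has no spectral gap. We keep the velocity potential in the fluid as an
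independent unknown, which makes the energy a local functional. We then move the
phase into the independent variable, so that only its gradient appears. This
device comes from the theory of dissipative wave trains \cite{DSSS}. Its
combination with a conserved energy is due to
\cite[Bukieda--Gar\'enaux--de Rijk]{BGdR} and \cite[Bukieda--de Rijk]{BdR}, for
one-dimensional model equations. These are the results closest to
Theorem~\ref{thmA}. In three dimensions the energy does not control the slope, so
the Taylor remainder is not small. We handle it by convexity in the highest
derivatives.

At small amplitude the Hessian reduces to that of a Ginzburg--Landau functional,
and the wedge is its Eckhaus band \cite{Eck,Mi97}. It is known from formal
computations that the envelope equation at the minimum speed is defocusing in
deep water \cite{MVW,MW,GP}. There this fact appears as an obstruction to small
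solitary waves; here it is the source of stability. The spectral statement uses
the Krein signature, in the spirit of \cite{MS}. Finally, global well-posedness
for a linear plate with mass, without a periodic background, was proved by
\cite[Alazard--Shao--Yang]{ASY}. Rotary inertia, included for instance in
\cite{DKP}, makes that part of our problem much simpler than theirs.

\section{The stability theorems for hydroelastic waves}\label{sec2}

\paragraph{The hydroelastic system.}
Let $d\in\{1,2\}$ be the horizontal dimension. The fluid fills
$\{-\tth<y<\eta(t,x)\}$, and $\psi$ is the trace of its velocity potential. The
energy density of the plate is $W(\nabla\eta,\nabla^2\eta)$. With
$\mathsf g:=\mathrm{Id}+p\otimes p$, it is given by
\[
 W(p,q)=\kappa\big(\sqrt{1+|p|^2}-1\big)
 +\frac b2\,\frac{\operatorname{tr}(\mathsf g^{-1}q\,\mathsf g^{-1}q)}{\sqrt{1+|p|^2}}
 \quad(\mathsf n=1),\qquad
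 W(p,q)=\frac\kappa2|p|^2+\frac b2|q|^2\quad(\mathsf n=0).
\]
For $\mathsf n=1$ and $d=1$ this is the energy of \cite{HLZZ}. For $d=2$ it
differs from the energy built on the squared mean curvature \cite{PT} by a
multiple of the null Lagrangian $(1+|p|^2)^{-3/2}\det q$, so the equations are
the same. Let $P(\eta)$ be the $L^2$-gradient of $\int W$, and $G(\eta)$ the
Dirichlet--Neumann operator. In a frame moving with velocity $ce_1$ the
equations are
\begin{equation}\label{WW}
\begin{aligned}
 \eta_t&=c\,\pa_1\eta+G(\eta)\psi,\\
 \psi_t&=c\,\pa_1\psi-\eta-\mathcal B(\eta,\psi)-P(\eta),
\end{aligned}
\qquad
 \mathcal B:=\frac{|\nabla\psi|^2}2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
A \emph{Stokes wave} is a smooth stationary solution $(\eta_*,\psi_*)$ that
depends only on $x_1$ and is $2\pi$-periodic, with $\eta_*>-\tth$ nonconstant.

We perturb it on $\X=\X_1$ or $\X=\X_1\times\X_2$. Here $\X_1$ is $\R$ or
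$\R/2\pi N\Z$ with $N\ge1$ an integer, and $\X_2$ is $\R$ or $\R/L\Z$ with
$L\ge1$.

\paragraph{The relative energy.}
Fix a smooth function $\chi$ with compact support in $(-\tth,0]$ such that
$\chi(0)=1$ and $1+\chi'(z)\eta_*(x)>0$. We flatten the fluid domain onto
$S:=\X\times(-\tth,0)$ by $y=z+\chi(z)\eta(x)$, with Jacobian $J=1+\chi'\eta$.
A configuration is a pair $U=(\eta,\Phi)$, where $\Phi(x,z)$ is a potential with
trace $\psi$, not necessarily harmonic. Let
$jU:=(\eta,\nabla\eta,\nabla^2\eta,\nabla_{x,z}\Phi)$. Energy minus $c$ times
momentum is the local functional
\begin{equation}\label{ell}
 \int\ell(jU):=\int_S\Big[\frac J2\Big|\nabla_x\Phi-\frac{\chi\Phi_z}{J}\nabla\eta\Big|^2
 +\frac{\Phi_z^2}{2J}+c\big(\chi\Phi_z\pa_1\eta-\chi'\eta\,\pa_1\Phi\big)\Big]
 +\int_\X\Big[\frac{\eta^2}2+W\Big].
\end{equation}
A bare integral sign always means such a sum of a bulk and a surface integral.
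The terms containing $c$ integrate to $c\int_\X\psi\,\pa_1\eta$. For harmonic
$\Phi$, the right-hand sides of \eqref{WW} are the gradient of \eqref{ell} in
$\psi$ and minus its gradient in $\eta$. The wave $U_*=(\eta_*,\Phi_*)$ is a
critical point of \eqref{ell}. If $\tth=\infty$, the derivatives of $\Phi_*$ are
$\cO(e^z)$.

Perturbations $v=(\zeta,\varphi)$, with $\varphi$ taken modulo constants, lie in
the energy space $\sH$ with norm
\[
 \|v\|^2:=\|\zeta\|_{H^2(\X)}^2+\|\nabla_{x,z}\varphi\|_{L^2(S)}^2 .
\]
We call $U\in U_*+\sH$ \emph{admissible} if $\nabla\eta$ is bounded and
$\inf J>0$. For such $U$ we define the relative energy, and we denote its
Hessian at the wave by $Q$:
\[
 \cE(U):=\int\big[\ell(jU)-\ell(jU_*)-\ell'(jU_*)(jU-jU_*)\big],\qquad
 Q(v):=\int\ell''(jU_*)[jv,jv].
\]
A \emph{trajectory} is a continuous curve $[0,T)\to U_*+\sH$ of admissible
configurations with $\cE(U(t))\le\cE(U(0))$.

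Every solution of \eqref{WW} with
$(\eta-\eta_*,\psi-\psi_*)\in C^1([0,T);H^5\times H^5)$ and $\inf J>0$ is a
trajectory. Indeed, the Lax--Milgram lemma gives $U-U_*\in C^1([0,T);\sH)$, and
integration by parts gives
$\frac{d}{dt}\cE=\int_\X(-\psi_t\eta_t+\eta_t\psi_t)=0$. The definition also
covers rougher solutions that satisfy the energy inequality.

\paragraph{Distance to the modulated waves.}
Let $\Theta$ be the space of real $\vt\in L^2(\X)$ with Fourier support in
$\{|\xi|\le\frac14\}$. Put $T_\vt(x):=x+\vt(x)e_1$. By Bernstein's inequality,
$\|\vt\|_{L^2}$ controls every $H^k$ and $C^k$ norm of $\vt\in\Theta$, and the
same holds for $\nabla\vt$. Fix $\delta_1>0$ so that
$\|\nabla\vt\|_{L^2}\le\delta_1$ implies $|\nabla\vt|\le\frac12$, and set
\[
 \cN(w,\vt):=\|w\|+\|\nabla\vt\|_{L^2},\qquad
 \dist(U):=\inf\big\{\cN(U\circ T_\vt-U_*,\vt):\ \vt\in\Theta,\ \|\nabla\vt\|_{L^2}\le\delta_1\big\}.
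\]
Clearly $\dist(U)\le\|U-U_*\|$. Composition with these maps $T_\vt$ is uniformly
bounded on $\sH$, so $\dist$ is Lipschitz continuous on $U_*+\sH$.

\paragraph{Bloch decomposition.}
For $\mu\in(-\frac12,\frac12]\times\R^{d-1}$, a Bloch function is
$v=e^{\im\mu\cdot x}\tilde v(x_1,z)$ with $\tilde v$ complex and $2\pi$-periodic
in $x_1$. On Bloch functions we denote by $Q_\mu$ and $\|\cdot\|^2$ the Hermitian
forms obtained by averaging over one period.

\begin{definition}\label{defES}
The wave $U_*$ is \emph{energetically stable} in dimension $d$ if there is
$c_*>0$ such that all Bloch functions satisfy
\[
 Q_\mu(v)\ge c_*\min_{\tau\in\mathbb C}
 \big(\|v-\tau e^{\im\mu\cdot x}\pa_1U_*\|^2+|\mu|^2|\tau|^2\big)\quad\text{if }|\mu|\le\tfrac14,
 \qquad Q_\mu(v)\ge c_*\|v\|^2\quad\text{if }|\mu|>\tfrac14 .
\]
It is \emph{spectrally stable} if the linearization of \eqref{WW} has no nonzero
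solution $e^{\lambda t}(\zeta,\hat\psi)$ with $(\zeta,\hat\psi)$ a smooth Bloch
function and $\Rea\lambda\ne0$.
\end{definition}

\begin{itemize}
\item \textbf{Notation:} $A\lesssim B$ means $A\le CB$. The constants $C$ and
$C^{-1}$ in our estimates never depend on $\X$ or on time. We write
$\langle\cdot\rangle$ for the mean over one period.
\end{itemize}

Our first result holds at any amplitude.

\begin{theorem}[Nonlinear stability]\label{thmA}
Let $U_*$ be energetically stable in dimension $d$, and let $M>0$. There are
$\delta_*,C>0$, independent of $\X$ and $T$, with the following property. Let
$U(t)$, $0\le t<T$, be a trajectory with $\dist(U(0))\le\delta_*$. If $d=2$,
assume also that $|\nabla\eta(t,x)|\le M$. Then
\[
 \dist(U(t))\le C\dist(U(0))\qquad\text{for all }t\in[0,T).
\]
\end{theorem}

In particular, suppose that $\|U(0)-U_*\|\le\delta\le\delta_*$. Then for each
$t$ there is a phase $\vt$ with
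\[
 \sup_{x}\big|\eta\big(t,x+\vt(x)e_1\big)-\eta_*(x_1)\big|+\sup_x|\nabla\vt(x)|\lesssim\delta .
\]
On every ball of radius $R$ the surface thus stays within $C(1+R)\delta$ of a
translate of the wave. The estimate also keeps $J$ away from zero, so the
flattening stays valid as long as the solution exists.

\paragraph{Small Stokes waves.}
For $\fp$ near $\fS$ there is no resonance between the first harmonic and the
others. The Crandall--Rabinowitz theorem then gives Stokes waves $U_\e$ with
speeds $c_\e$; see \cite[Theorem 2.1]{HLZZ} and \cite{HLZZ2}. The same argument
applies to $\mathsf n=0$. The waves depend smoothly on $(\e,\fp)$, with $\eta_\e$
even and $\Phi_\e$ odd. We normalize them so that the coefficient of $\cos x_1$
in $\eta_\e$ is $\e$. Then $U_{-\e}(x)=U_\e(x+\pi e_1)$, $c_{-\e}=c_\e$, and
\begin{equation}\label{U1}
 U_\e=\e U_1+\cO(\e^2),\qquad
 U_1=\big(\cos x_1,\ c_0\ff\,E_1(z)\sin x_1\big),\qquad
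 E_k(z):=\frac{\cosh(k(z+\tth))}{\cosh(k\tth)} ,
\end{equation}
with $E_k=e^{kz}$ in deep water. If $\tth=\infty$, a neighborhood of $\fp$ means
a neighborhood in $(\kappa,b)$.

\begin{theorem}[Stable Stokes waves]\label{thmB}
Let $\fp_0\in\fS$ satisfy $\Gamma(\fp_0)>0$, put $\Lambda=\Lambda(\fp_0)$, and
let $\theta\in(0,1)$. There are $\e_0>0$ and a neighborhood of $\fp_0$ such that,
for $\fp$ in this neighborhood, $0<\e<\e_0$ and $d\in\{1,2\}$:
\begin{itemize}
\item[(i)] if $(\sv')^2\le(1-\theta)\Lambda\e^2$, then $U_\e$ is energetically
stable, and hence nonlinearly stable in the sense of Theorem~\ref{thmA};
\item[(ii)] if $(\sv')^2\ge(1+\theta)\Lambda\e^2$, then $Q_\mu$ takes negative
values for some $\mu$;
\item[(iii)] $U_\e$ is spectrally stable, whatever the size of $\sv'/\e$.
\end{itemize}
\end{theorem}

\paragraph{Plates with inertia.}
Let $d=1$, $\mathsf n=0$ and $\cM:=\mathsf m-\iota\pa_x^2$, where $\mathsf m>0$
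is the mass and $\iota>0$ the rotary inertia of the plate. In the laboratory
frame the fluid pressure equals $\cM\eta_{tt}+P(\eta)$. In the moving frame this
gives
\begin{equation}\label{WWi}
 \eta_t=c\eta_x+G(\eta)\psi,\qquad
 \Pi_t=c\Pi_x-\eta-\mathcal B(\eta,\psi)-b\eta_{xxxx}+\kappa\eta_{xx},\qquad
 \Pi=\psi+\cM G(\eta)\psi .
\end{equation}
The stationary solutions of \eqref{WWi} are those of \eqref{WW} with the
effective coefficients
\begin{equation}\label{eff}
 \kappa_{\rm eff}=\kappa-\mathsf mc^2,\qquad b_{\rm eff}=b-\iota c^2 .
\end{equation}

\begin{theorem}[Global existence and stability]\label{thmC}
Let $b_{\rm eff}>0$, and let $U_*$ be an energetically stable wave of speed $c$
for the coefficients \eqref{eff}. There are $\delta_*,C>0$, independent of $\X$,
with the following property. Every datum
$(\eta-\eta_*,\Pi-\Pi_*)\in H^2(\X)\times H^{-1}(\X)$ of norm $\delta\le\delta_*$
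generates a unique global solution of \eqref{WWi} in $C(\R;H^2\times H^{-1})$,
and
\[
 \dist(U(t))+\|\eta_t(t)\|_{H^1}\le C\delta\qquad\text{for all }t\in\R .
\]
\end{theorem}

Such waves exist for every sufficiently light plate without tension on deep
water; see Appendix~\ref{appB}.

\section{Modulated Energy Estimates}\label{sec3}

In this section $U_*$ is energetically stable. By the chain rule,
$(jU)\circ T_\vt$ is a linear function of $j(U\circ T_\vt)$, with coefficients
smooth in $(\nabla\vt,\nabla^2\vt)$. So there is a smooth density $\tilde\ell$
such that
\[
 \tilde\ell\big(j(U\circ T_\vt),\nabla\vt,\nabla^2\vt\big)=(1+\pa_1\vt)\,\ell(jU)\circ T_\vt .
\]
It does not depend on $\vt$ itself. Let $R(w,\vt)$ be the remainder in the
first-order Taylor expansion of $\tilde\ell$ at $(jU_*,0,0)$ with increment
$(jw,\nabla\vt,\nabla^2\vt)$. Let $\widetilde Q(w,\vt)$ be the integral of the
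Hessian of $\tilde\ell$ at the same point, evaluated on this increment.

\begin{lemma}\label{lem1}
Let $U$ be admissible, $\vt\in H^4(\X)$, $|\nabla\vt|\le\frac12$, and
$w=U\circ T_\vt-U_*$. Then $\cE(U)=\int R(w,\vt)$. Moreover, for all $w\in\sH$
and $\vt\in H^4(\X)$,
\begin{equation}\label{QQ}
 \widetilde Q(w,\vt)=Q(w-\vt\,\pa_1U_*).
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $w$ and $\vt$ are smooth and compactly supported in $x$. Since
$U_*$ is critical, the linear term in $\cE$ integrates to zero. A change of
variables gives
\[
 \cE(U)=\int\big[\ell(jU)-\ell(jU_*)\big]
 =\int\big[\tilde\ell(jU_*+jw,\nabla\vt,\nabla^2\vt)-\tilde\ell(jU_*,0,0)\big].
\]
Replace $(w,\vt)$ by $(sw,s\vt)$. Then $U=U_*+s(w-\vt\pa_1U_*)+\cO(s^2)$, so the
left side is $\frac12s^2Q(w-\vt\pa_1U_*)+\cO(s^3)$. Hence the linear term on the
right integrates to zero, and the quadratic terms agree. This proves both
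identities.

In general, cut off and mollify $w$ and $\vt$. The approximations converge in
$\sH\times H^4$, their slopes stay bounded, and $J$ stays bounded below. Both
sides pass to the limit by dominated convergence.
\end{proof}

For $w=(\zeta,\varphi)$ define
\[
 \sP w:=\langle(\pa_1\eta_*)^2\rangle^{-1}\,\mathbf 1_{|D|\le1/4}(\zeta\,\pa_1\eta_*)\in\Theta .
\]
Then $\|\sP w\|_{L^2}\lesssim\|\zeta\|_{L^2}$, and $\sP(\vt\,\pa_1U_*)=\vt$ for
$\vt\in\Theta$.

\begin{lemma}\label{lem2}
For all $w\in\sH$ and $\vt\in\Theta$ one has
$\cN(w,\vt)^2\lesssim\widetilde Q(w,\vt)+\|\sP w\|_{L^2}^2$.
\end{lemma}

\begin{proof}
Decompose $v=w-\vt\pa_1U_*$ into Bloch functions $v_\mu$. This diagonalizes $Q$
and $\|\cdot\|^2$. The minimizer $\tau(\mu)$ in Definition~\ref{defES} is unique,
linear in $v_\mu$, and bounded by $C\|v_\mu\|$. It is therefore the Fourier
transform of a real function $-\vt_1\in\Theta$. With $w_1:=v+\vt_1\pa_1U_*$,
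Definition~\ref{defES} and \eqref{QQ} give
$\cN(w_1,\vt_1)^2\lesssim\widetilde Q(w,\vt)$.

Now $w_1-w=(\vt_1-\vt)\pa_1U_*$, so $\vt_1-\vt=\sP w_1-\sP w$. Hence
$\cN(w,\vt)\lesssim\cN(w_1,\vt_1)+\|\sP w\|_{L^2}$.
\end{proof}

\begin{lemma}[Choice of the phase]\label{lem3}
If $\delta:=\dist(U)>0$ is small, there is $\vt\in\Theta$ such that
$w=U\circ T_\vt-U_*$ satisfies
\[
 \delta\le\cN(w,\vt)\lesssim\delta,\qquad \|\sP w\|_{L^2}\lesssim\delta^2 .
\]
\end{lemma}

\begin{proof}
Choose $\vt_0$ such that $w_0=U\circ T_{\vt_0}-U_*$ satisfies
$\cN(w_0,\vt_0)\le2\delta$. Set $\vt':=-\sP w_0$ and $\vt:=\vt_0+\vt'$. Then
$T_\vt=T_{\vt_0}\circ T_{\vt''}$, where $\vt''$ solves
\[
 \vt''(x)\Big(1+\int_0^1\pa_1\vt_0\big(x+s\vt''(x)e_1\big)\,ds\Big)=\vt'(x).
\]
It follows that $\|\vt''\|_{H^2\cap C^2}\lesssim\delta$ and
$\|\vt''-\vt'\|_{L^2}\lesssim\delta^2$. Since
$w=(U_*+w_0)\circ T_{\vt''}-U_*$, we get $\|w\|\lesssim\delta$. The first
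component of $w$ is $\zeta_0+\vt'\pa_1\eta_*$ up to $\cO(\delta^2)$ in $L^2$.
Thus $\sP w=\sP w_0+\vt'+\cO(\delta^2)=\cO(\delta^2)$.
\end{proof}

\begin{proposition}[Nonlinear coercivity]\label{prop}
For every $M$ there are $\delta_0,C>0$ such that, if $|\nabla\eta|\le M$ and
$\dist(U)\le\delta_0$, then $U$ is admissible and
\[
 C^{-1}\dist(U)^2\le\cE(U)\le C\dist(U)^2 .
\]
\end{proposition}

\begin{proof}
Consider any $\vt$ for which $\cN:=\cN(w,\vt)$ is small, where
$w=(\zeta,\varphi)=U\circ T_\vt-U_*$. Since $H^2\subset L^\infty$, the Jacobian
$J$ is bounded below. Split the increment into its lower-order and top-order
parts,
\[
 \xi:=(\zeta,\nabla\zeta,\nabla\vt,\nabla^2\vt),\qquad Z:=(\nabla^2\zeta,\nabla_{x,z}\varphi).
\]
Then $\xi$ depends only on $x$ and is bounded in terms of $M$, and
$\|\xi\|_{H^1}+\|Z\|_{L^2}\lesssim\cN$.

The density $\tilde\ell$ is a quadratic polynomial in the top-order variables.
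Let $\mathbb A$ be its Hessian in these variables at the perturbed state, and
$\mathbb A_*$ the same Hessian at the wave. Both are bounded and uniformly
positive definite, and $|\mathbb A-\mathbb A_*|\lesssim|\xi|$. Taylor's formula
in the lower-order variables gives
\begin{equation}\label{Taylor}
 R(w,\vt)=\tfrac12\mathbb A[Z,Z]+\beta_1[\xi,Z]+\beta_2[\xi,\xi]
 +\cO\big(e^z(|\xi|^2|Z|+|\xi|^3)\big).
\end{equation}
Here $z=0$ on the surface, and $\beta_1,\beta_2$ and their $x$-derivatives are
$\cO(e^z)$. Since $\xi$ is bounded, Lemma~\ref{lem1} gives
$|\cE(U)|\lesssim\cN^2$. This proves the upper bound, and also the case
$\dist(U)=0$.

For the lower bound take $\vt$ from Lemma~\ref{lem3}. Write $B(w,\vt)$ for the
integral of the two terms containing $\beta_1,\beta_2$. As
$H^1(\X)\subset L^3\cap L^4$, we have
\[
 \cE(U)=\tfrac12\int\mathbb A[Z,Z]+B(w,\vt)+\cO(\cN^3),\qquad
 \tfrac12\widetilde Q(w,\vt)=\tfrac12\int\mathbb A_*[Z,Z]+B(w,\vt).
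\]
If $d=2$, then $\mathbb A-\mathbb A_*$ need not be uniformly small, so we
mollify. For $0<\varrho<1$ let $m:=e^{\varrho^2\Delta_x}$, $\bar w:=mw$,
$\bar Z:=mZ$ and $Z':=Z-\bar Z$. We use three estimates.

First, $\|(1-m)g\|_{L^2}\le\varrho\|\nabla_xg\|_{L^2}$. We apply this to $\xi$
and, after moving $1-m$ off $Z$, to $\beta_1\xi$. It gives
$|B(w,\vt)-B(\bar w,\vt)|\lesssim\varrho\,\cN^2$.

Second, $\|\bar Z\|_{L^\infty_xL^2_z}\lesssim\varrho^{-1}\cN$. We may therefore
replace $\mathbb A$ by $\mathbb A_*$ in the last two terms of
\[
 \mathbb A[Z,Z]=\mathbb A[Z',Z']+2\mathbb A[Z',\bar Z]+\mathbb A[\bar Z,\bar Z],
\]
at the cost of an integrated error $\cO(\varrho^{-1}\cN^3)$.

Third, $\mathbb A_*^{1/2}$ is Lipschitz in $x$, so its commutator with $m$ has
norm $\cO(\varrho)$ on $L^2$. Since $m(1-m)\ge0$, this gives
$\int\mathbb A_*[Z',\bar Z]\ge-C\varrho\,\cN^2$.

Together these estimates yield
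\[
 \cE(U)\ge\tfrac12\widetilde Q(\bar w,\vt)+C^{-1}\|Z'\|_{L^2}^2-C(\varrho+\varrho^{-1}\cN)\,\cN^2 .
\]
We also have $\|w-\bar w\|\lesssim\|Z'\|_{L^2}+\varrho\cN$ and
$\|\sP\bar w\|_{L^2}\lesssim\cN^2+\varrho\cN$. Applying Lemma~\ref{lem2} to
$(\bar w,\vt)$, we obtain
\[
 \cE(U)\ge C^{-1}\cN^2-C(\varrho+\varrho^{-1}\cN)\,\cN^2 .
\]
Choose first $\varrho$ and then $\delta_0$ small. Since $\cN\ge\dist(U)$, the
lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $d=1$, the embedding $H^2\subset C^1$ shows that
$|\eta_x|\le2\max|\eta_*'|+1$ whenever $\dist(U)$ is small, and we use this
number as $M$. As long as $\dist(U(t))\le\delta_0$, Proposition~\ref{prop} gives
\[
 \dist(U(t))^2\le C\,\cE(U(t))\le C\,\cE(U(0))\le C^2\dist(U(0))^2 .
\]
If $\delta_*$ is small, the right side is at most $\delta_0^2/4$. Since
$t\mapsto\dist(U(t))$ is continuous, the bound holds on all of $[0,T)$.
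\end{proof}

\section{Matrix Representation of $Q_\mu$ near the Slowest Wave}\label{sec4}

We now prove Theorem~\ref{thmB}. It suffices to take $d=2$, since the fibers for
$d=1$ are those with $\mu_2=0$. We drop the index $\mu$ and expand
\[
 Q=Q^{(0)}+\e Q^{(1)}+\e^2Q^{(2)}+\cO(\e^3).
\]
The terms are bounded forms, uniformly in $\mu$ and locally uniformly in $\fp$.
We write $o(1)$ for a quantity that tends to zero as
$(\e,\mu,\fp)\to(0,0,\fp_0)$.

\paragraph{The flat form.}
A Bloch function has wave vectors $K=ne_1+\mu$, and we call $n\in\Z$ the
harmonic. Put
\[
 \mathsf s(K):=1+\kappa|K|^2+b|K|^4,\qquad G_0(K):=|K|\tanh(\tth|K|).
\]
Define $\mathsf L\zeta$ by
$(\mathsf L\zeta)_K:=-\im c_0K_1G_0(K)^{-1}\zeta_KE_{|K|}(z)$. Completing the
square in $\varphi$ gives
\begin{equation}\label{flat}
 Q^{(0)}(v)=\sum_KD(K)|\zeta_K|^2+\|\nabla(\varphi-\mathsf L\zeta)\|_{L^2}^2,\qquad
 D(K):=\mathsf s(K)\Big(1-\frac{c_0^2K_1^2}{\sv(|K|)^2|K|^2}\Big).
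\end{equation}
At $K=0$ we set $\mathsf L=0$ and $D=1$.

For $\fp_0\in\fS$, the ratio $D/\mathsf s$ is bounded below by a positive
constant outside any neighborhood of $\pm e_1$. Hence, for each $\mu_0>0$,
\begin{equation}\label{far}
 Q(v)\gtrsim\|v\|^2\qquad\text{if }|\mu|\ge\mu_0,
\end{equation}
provided $\e$ and $\fp-\fp_0$ are small in terms of $\mu_0$. Since $D$ is even,
$D(e_1)=0$ and $\mathsf s(e_1)=\ff c_0^2$, Taylor expansion at $e_1$ gives
\begin{equation}\label{Dexp}
\begin{aligned}
 \tfrac14\big(D(e_1+\mu)+D(-e_1+\mu)\big)&=\sd+o(1)|\mu|^2,
 \qquad \sd:=\tfrac12\ff c_0\big(\sv''\mu_1^2+c_0\mu_2^2\big),\\
 \tfrac14\big(D(e_1+\mu)-D(-e_1+\mu)\big)&=\ff c_0\sv'\mu_1+\cO(|\mu|^3).
\end{aligned}
\end{equation}

\paragraph{A basis adapted to the translation mode.}
Let $|\mu|\le\frac14$. Put $\zeta_q:=e^{\im\mu\cdot x}\cos x_1$ and
$\zeta_p:=-e^{\im\mu\cdot x}\sin x_1$, and define
\[
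 q:=(\zeta_q,\mathsf L\zeta_q),\qquad
 p:=\e^{-1}e^{\im\mu\cdot x}\pa_1U_\e+p',\qquad
 p':=(\zeta_p,\mathsf L\zeta_p)-e^{\im\mu\cdot x}\pa_1U_1 .
\]
By \eqref{U1}, both $p'$ and $q-e^{\im\mu\cdot x}U_1$ are $\cO(|\mu|)$. They are
independent of $\e$ and contain only the harmonics $\pm1$. At $\e=0$ we have
$p=(\zeta_p,\mathsf L\zeta_p)$.

Every Bloch function can be written uniquely as $v=\tau p+\alpha q+r$, where the
first component of $r$ has no harmonics $\pm1$. By \eqref{flat},
$Q^{(0)}(r)\gtrsim\|r\|^2$. We use the weighted norm
\[
 \tn v^2:=|\mu|^2|\tau|^2+(\e^2+|\mu|^2)|\alpha|^2+\|r\|^2 .
\]

\begin{lemma}\label{lem4}
Let $\fB(a,r):=|a|^2Q^{(2)}(q,q)+2\Rea\big(a\,Q^{(1)}(q,r)\big)+Q^{(0)}(r)$. Then
\begin{equation}\label{master}
 Q(v)=\sd\,(|\tau|^2+|\alpha|^2)+2\ff c_0\sv'\mu_1\Rea(\im\tau\bar\alpha)
 +\fB(\e\alpha,r)+o(1)\tn v^2 .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{QQ} holds on each Bloch fiber, as one sees by cutting off a
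Bloch function over many periods. The density $\tilde\ell$ vanishes to second
order at $jU=0$, for all values of $\nabla\vt$ and $\nabla^2\vt$. In
$\widetilde Q$, the coefficients of the mixed terms are therefore divisible by
$\e$, and those of the terms quadratic in $\vt$ are divisible by $\e^2$.

Take $\vt=-\e^{-1}e^{\im\mu\cdot x}$, and recall that only derivatives of $\vt$
enter $\widetilde Q$. It follows that $Q(p,p)$ is $|\mu|^2$ times a smooth
function of $\e$, and that $Q(p,\cdot)$ is $|\mu|$ times a bounded functional
that is smooth in $\e$. The bounds are uniform in $\mu$.

The symmetry $U_{-\e}(x)=U_\e(x+\pi e_1)$ shows that $Q(p,q)$ and $Q(q,q)$ are
even in $\e$. Evaluating at $\e=0$ with \eqref{flat} and \eqref{Dexp}, we find
\[
\begin{aligned}
 Q(p,p)&=\sd+o(1)|\mu|^2, &
 Q(q,q)&=\sd+o(1)|\mu|^2+\e^2Q^{(2)}(q,q)+\cO(\e^3),\\
 Q(p,q)&=\im\ff c_0\sv'\mu_1+\cO(|\mu|^3+\e^2|\mu|),\quad &
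 Q(q,r)&=\e Q^{(1)}(q,r)+\cO(\e^2)\|r\|,\\
 Q(p,r)&=\cO(\e|\mu|)\|r\|, &
 Q(r,r)&=Q^{(0)}(r)+\cO(\e)\|r\|^2 .
\end{aligned}
\]
Each error term contributes $o(1)\tn v^2$ to $Q(v)$.
\end{proof}

\begin{lemma}[The amplitude block]\label{lem5}
One has $\min_r\fB(1,r)\ge8\Gamma-o(1)$. If $\mu=(\mu_1,0)\ne0$, then
$\min_r\fB(1,r)=8\Gamma+o(1)$.
\end{lemma}

\begin{proof}
The cubic part of $\ell$ is
\[
 \ell_3=\tfrac12\chi'\eta\,(|\nabla_x\Phi|^2-\Phi_z^2)-\chi\Phi_z\nabla\eta\cdot\nabla_x\Phi .
\]
Since $jq=e^{\im\mu\cdot x}jU_1+\cO(|\mu|)$, we have
\[
 Q^{(1)}(q,r)=2\int e^{\im\mu\cdot x}\ell_3'(jU_1)\,\overline{jr}+\cO(|\mu|)\|r\| .
\]
The integral involves only the harmonics $0$ and $\pm2$ of $r$. As $Q^{(0)}$ is
diagonal in the harmonics, the minimization splits, up to an error $\cO(|\mu|)$.
The contribution of the harmonics $\pm2$ is continuous at $\mu=0$, and so is
$Q^{(2)}(q,q)$.

Consider the harmonic $0$, that is, $r=e^{\im\mu\cdot x}(A_0,\varphi(z))$, and put
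$\beta:=\im\mu_1\varphi(0)$. By \eqref{U1}, the mean values of the coefficients
of $\eta$ and $\pa_1\Phi$ in $\ell_3'(jU_1)$ are
\[
 \tfrac14c_0^2\ff^2\chi'\,\big(E_1^2-(E_1')^2\big)=a_1\chi'
 \qquad\text{and}\qquad a_2(\chi E_1)' .
\]
Those of $\Phi_z$ and $\pa_2\Phi$ vanish, and the term in $\nabla\eta$
contributes $\cO(|\mu|)\|r\|$. On the support of $\chi$ we have
$\varphi(z)=\varphi(0)+\cO(\|r\|)$. Hence
\[
 Q^{(1)}(q,r)=2(a_1\bar A_0+a_2\bar\beta)+\cO(|\mu|)\|r\| .
\]
Minimizing $Q^{(0)}(r)$ at fixed $A_0$ and $\varphi(0)$ gives
\[
 \mathsf s(\mu)|A_0|^2-2c_0\Rea(A_0\bar\beta)+H|\beta|^2,\qquad H:=G_0(\mu)/\mu_1^2 .
\]
If $\mu_1=0$, then $\beta=0$ and we put $H=\infty$. The harmonic $0$ therefore
contributes
\[
 -4a_1^2-\frac{4(a_2+c_0a_1)^2}{H-c_0^2}+o(1)
\]
to the minimum. Only the second term depends on the way $\mu$ tends to $0$, and
it is absent at $\mu=0$. By Lemma~\ref{lemA}, the full minimum at $\mu=0$ is
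$8\Gamma_{\rm per}$. Thus
\[
 \min_r\fB(1,r)=8\Gamma_{\rm per}-\frac{4(a_2+c_0a_1)^2}{H-c_0^2}+o(1).
\]
Finally $H\ge G_0(\mu)/|\mu|^2$, with equality if $\mu_2=0$, and
$G_0(\mu)/|\mu|^2\to\tth$ as $\mu\to0$. Now compare with \eqref{Gamma}.
\end{proof}

We also have $\fB(a,r)\ge C^{-1}\|r\|^2-C|a|^2$. A convex combination of this
bound and Lemma~\ref{lem5} shows that for each $\theta'>0$ there is
$c_{\theta'}>0$ with
\begin{equation}\label{Bcoer}
 \fB(a,r)\ge\big(8\Gamma-\theta'-o(1)\big)|a|^2+c_{\theta'}\|r\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmB}]
(i) By the definitions of $\Lambda$ and $\sd$, the hypothesis gives
\[
 (\ff c_0\sv'\mu_1)^2\le(1-\theta+o(1))\,8\Gamma\e^2\,\sd .
\]
The second term of \eqref{master} is thus at most
$\sqrt{1-\theta+o(1)}\,(\sd|\tau|^2+8\Gamma\e^2|\alpha|^2)$ in absolute value.
Take $\theta'$ small in \eqref{Bcoer}. We obtain $Q(v)\gtrsim\tn v^2$ for
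$|\mu|\le\mu_0$, once $\mu_0$, $\e$ and $\fp-\fp_0$ are small. Since
$\|p'\|\lesssim|\mu|$,
\[
 \big\|v-\tfrac\tau\e\,e^{\im\mu\cdot x}\pa_1U_\e\big\|^2+|\mu|^2\big|\tfrac\tau\e\big|^2
 \lesssim\e^{-2}\tn v^2 .
\]
Together with \eqref{far}, this is Definition~\ref{defES}, with $c_*$ of order
$\e^2$.

(ii) Take $\mu=(\e^2,0)$ and $\alpha=1$, and let $r$ minimize $\fB(\e,\cdot)$.
Choose $\tau$ with $\sd|\tau|^2=8\Gamma\e^2$, and with the argument that
minimizes the second term of \eqref{master}. Then $\tn v\lesssim\e$, and
Lemma~\ref{lem5} gives
\[
 Q(v)\le\big(16\Gamma(1-\sqrt{1+\theta})+o(1)\big)\e^2<0 .
\]

(iii) Let $\hat\psi$ be the trace of $\varphi$, and consider the Hermitian form
\[
 \Omega(v,v'):=\im\langle\zeta\,\overline{\hat\psi'}\rangle-\im\langle\hat\psi\,\overline{\zeta'}\rangle .
\]
Let $v$ be an eigenfunction with eigenvalue $\lambda$, with $\varphi$ the
linearized potential. The Hamiltonian structure gives
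$Q(v)=-\im\lambda\,\Omega(v,v)$. If $\Rea\lambda\ne0$, both forms vanish at $v$.
For $\mu\ne0$ it therefore suffices to show that
\[
 Q^\sharp:=Q+\sv'\mu_1\Omega
\]
is positive definite.

Since $\pa_1U_\e$ and $U_1$ are real, $\Omega(p,p)$ and $\Omega(q,q)$ are
$\cO(|\mu|)$. By \eqref{U1}, $\Omega(p,q)=-\im\ff c_0+\cO(\e+|\mu|)$. The trace
inequality $\sum_KG_0(K)|\hat\psi_K|^2\le\|v\|^2$ gives
$|\mu|\,|\Omega(r,r)|\lesssim\|r\|^2$. It also gives
$|\Omega(p,r)|+|\Omega(q,r)|\lesssim\|r\|$, because the first components of $p$
and $q$ have no harmonic $0$. As $\sv'=o(1)$, the term $\sv'\mu_1\Omega$ cancels
the second term of \eqref{master} up to $o(1)\tn v^2$. By \eqref{Bcoer},
$Q^\sharp(v)\gtrsim\tn v^2$ for $|\mu|\le\mu_0$. For $|\mu|\ge\mu_0$ the form
$\Omega$ is bounded, and \eqref{far} applies.

For $\mu=0$, the same bound shows that $Q(v)=0$ forces $v$ to be a multiple of
$\pa_1U_\e$, up to a constant potential. Such a $v$ lies in the kernel of the
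linearized operator, so $\lambda=0$.
\end{proof}

\section{Global Solutions for Plates with Inertia}\label{sec5}

Here $d=1$, and $\cE$ is formed with the coefficients \eqref{eff}. The unknown
$u=(\zeta,\varpi):=(\eta-\eta_*,\Pi-\Pi_*)$ lies in the open set
$\mathcal U:=\{\inf J>0\}$ of $\mathcal X:=H^2\times H^{-1}$. We call a subset of
$\mathcal U$ \emph{controlled} if $\|u\|_{\mathcal X}$ and $1/\inf J$ are bounded
on it. We write the kinetic density in \eqref{ell} as
$\frac12A(\eta)\nabla\Phi\cdot\nabla\Phi$, and put $A_*:=A(\eta_*)$.

\begin{lemma}\label{lem6}
System \eqref{WWi} is locally well posed in $\mathcal U$. A solution extends as
long as it stays in a controlled set, and it conserves
\[
 \mathcal H:=\cE(U)+\tfrac12\int_\X\eta_t\,\cM\eta_t .
\]
Moreover, $\|U-U_*\|+\|\eta_t\|_{H^1}\lesssim\|u\|_{\mathcal X}$ for small $u$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of functions $\varphi$ with
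$\nabla\varphi\in L^2(S)$ and trace $\hat\psi\in L^2(\X)$. The relation
$G(\eta)\psi=\cM^{-1}(\Pi-\psi)$ says that $\varphi=\Phi-\Phi_*$ solves
\begin{equation}\label{Robin}
 \int_SA\nabla\varphi\cdot\nabla\varphi'+\int_\X\hat\psi'\cM^{-1}\hat\psi
 =\int_\X\hat\psi'\cM^{-1}\varpi-\int_S(A-A_*)\nabla\Phi_*\cdot\nabla\varphi'
 \qquad\text{for all }\varphi'\in\mathcal V .
\end{equation}
The left side is coercive on $\mathcal V$. So there is a unique solution, and
$\|\varphi\|_{\mathcal V}\lesssim\|u\|_{\mathcal X}$ on controlled sets. Since
$\eta_t=c\zeta_x+\cM^{-1}(\varpi-\hat\psi)$, the last assertion follows.

Differentiate \eqref{Robin} in $x$, at first for smooth $\zeta$. The commutator
term satisfies
\[
 \|(\pa_xA)\nabla\varphi\|_{L^2}\lesssim\|\nabla\varphi\|_{L^2}
 +\|\zeta\|_{H^2}\|\nabla\varphi\|_{L^\infty_xL^2_z},\qquad
 \|\nabla\varphi\|^2_{L^\infty_xL^2_z}\lesssim\|\nabla\varphi\|_{L^2}\|\nabla\varphi\|_{H^1_xL^2_z}.
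\]
By Young's inequality and approximation, the problem is boundedly solvable with
one more $x$-derivative on the data and on the solution. Since $H^1(\X)$ is an
algebra, the map $u\mapsto(\varphi,\pa_x\varphi)\in\mathcal V^2$ is smooth, with
derivatives bounded on controlled sets.

For harmonic $\Phi$, the term $\mathcal B$ is the gradient in $\eta$ of
$\frac12\int_SA\nabla\Phi\cdot\nabla\Phi$. Therefore
$\mathcal B-\mathcal B_*=n_0-\pa_xn_1$, where $n_0$ and $n_1$ are integrals in
$z$, over the support of $\chi$, of differences of quadratic expressions in
$\nabla\Phi$. They are smooth functions of $u$ with values in $H^1$. The system
reads
\begin{equation}\label{semi}
 \zeta_t=\big[c\zeta_x+\cM^{-1}\varpi\big]-\cM^{-1}\hat\psi,\qquad
 \varpi_t=\big[c\varpi_x-b\zeta_{xxxx}-\zeta\big]+\kappa\zeta_{xx}-n_0+\pa_xn_1 .
\end{equation}
The bracketed operator is skew-adjoint for the equivalent norm on $\mathcal X$
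whose square is $\int_\X(b\zeta_{xx}^2+\zeta^2+\varpi\cM^{-1}\varpi)$. The other
terms define a smooth map $\mathcal U\to\mathcal X$ that is Lipschitz on
controlled sets. The theory of semilinear equations
\cite[Theorems 6.1.4 and 6.1.5]{Pazy} gives unique local solutions, continuous
dependence, and the continuation criterion. It also shows that data in the
domain of the bracketed operator give solutions in $C^1_t\mathcal X$.

For such solutions, $\Pi=\psi+\cM(\eta_t-c\eta_x)$. The gradients of $\cE$ in
$\psi$ and $\eta$ are therefore $\eta_t$ and
$-\psi_t-\cM(\eta_{tt}-2c\eta_{tx})$. Hence
\[
 \frac{d}{dt}\cE=-\int_\X\eta_t\,\cM(\eta_{tt}-2c\eta_{tx})=-\frac12\frac{d}{dt}\int_\X\eta_t\,\cM\eta_t .
\]
Conservation for general data follows by continuous dependence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Lemma~\ref{lem6}, $\mathcal H\lesssim\delta^2$. Proposition~\ref{prop} and the
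continuity argument of Theorem~\ref{thmA} then give
$\dist(U(t))+\|\eta_t\|_{H^1}\lesssim\delta$ on the interval of existence. In
particular, $\eta$, $\eta_x$ and $1/J$ stay uniformly bounded. It remains to
bound $\|u\|_{\mathcal X}$ on finite time intervals.

The bound on $\eta_t$ gives $\|\zeta(t)\|_{L^2}\lesssim\delta(1+|t|)$. Formula
\eqref{Taylor} with $\vt=0$ and bounded $\xi$, followed by interpolation of
$\|\zeta_x\|_{L^2}$, gives
\[
 \cE\ge C^{-1}\|U-U_*\|^2-C\|\zeta\|_{L^2}^2 .
\]
So $\|U-U_*\|$ is bounded on finite intervals. Since
$\varpi=\hat\psi+\cM(\eta_t-c\zeta_x)$, the derivative $\varpi_x$ is bounded in
$H^{-2}$. The functions $n_0,n_1$ are bounded in $L^1+L^2\subset H^{-1}$. By
\eqref{semi}, $\varpi_t$ is bounded in $H^{-2}$, and hence so is $\varpi$. The
bounds on $\varpi$ and $\varpi_x$ control $\varpi$ in $H^{-1}$. The solution
stays in a controlled set on every finite interval, so it is global.
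\end{proof}

\appendix

\section{Expansion of the Co-periodic Energy}\label{appA}

\begin{lemma}\label{lemA}
At $\mu=0$ one has $\min_r\fB(1,r)=8\Gamma_{\rm per}$.
\end{lemma}

\begin{proof}
Consider $2\pi$-periodic configurations depending on $x=x_1$, with $\eta$ even
and $\Phi$ odd. Fix the coefficient $A$ of $\cos x$ in $\eta$. Let
$\mathcal W(A)$ be the local minimum of the mean of \eqref{ell}, at speed
$c=c_\e$, over the remaining variables. Then $\mathcal W'(\e)=0$, and
$\mathcal W''(\e)$ is the Schur complement $\min_rQ(U_1+r)$. Variations of the
opposite parity decouple by reflection symmetry. Rescaling $r$ by $\e$ shows that
\[
 \mathcal W''(\e)=\e^2\min_r\fB(1,r)+\cO(\e^3).
\]

We now compute $\mathcal W$. Minimization over $\Phi$ leaves
\[
 \big\langle\tfrac12\eta^2+W\big\rangle-\tfrac12c^2\mathcal K(\eta),\qquad
 \mathcal K(\eta):=\langle\eta_x\,G(\eta)^{-1}\eta_x\rangle .
\]
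The first terms of the expansion of $G(\eta)$ are \cite{CS}
\[
 G_1=-\pa_x\eta\pa_x-G_0\eta G_0,\qquad
 G_2=\tfrac12\big(\pa_x^2\eta^2G_0+G_0\eta^2\pa_x^2\big)+G_0\eta G_0\eta G_0 .
\]
Let $F:=-\pa_xG_0^{-1}\pa_x$, which annihilates constants, and let
$g:=G_0^{-1}\eta_x$. Then $g_x=-F\eta$ and $G_1g=\pa_x(\eta F\eta)-G_0(\eta\eta_x)$.
The cubic part of $\mathcal K$ is $-\langle gG_1g\rangle$, and its quartic part is
$\langle G_1g\cdot G_0^{-1}G_1g\rangle-\langle gG_2g\rangle$. Integration by parts
gives
\[
 \mathcal K=\langle\eta F\eta\rangle+\big\langle\eta\big(\eta_x^2-(F\eta)^2\big)\big\rangle
 +\big\langle\eta^2\eta_{xx}F\eta+\eta F\eta\cdot F(\eta F\eta)\big\rangle+\cO(\eta^5).
\]
The symbol of $F$ is $\ff$ on the first harmonic and $\ff+\ff^{-1}$ on the
second. Insert $\eta=A\cos x+A_0+A_2\cos2x+\cO(A^3)$ with $A_0,A_2=\cO(A^2)$. Up
to $\cO(A^6)$,
\[
\begin{aligned}
 \mathcal K&=\tfrac12\ff A^2+\tfrac12(\ff+\ff^{-1})A_2^2+\tfrac12(1-\ff^2)A^2A_0
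 +\tfrac14(1-3\ff^2)A^2A_2+\tfrac18\ff(\ff^2-2)A^4,\\
 \big\langle\tfrac12\eta^2+W\big\rangle&=\tfrac14(1+\kappa+b)A^2+\tfrac14(1+4\kappa+16b)A_2^2
 +\tfrac12A_0^2-\tfrac{\mathsf n}{64}(3\kappa+10b)A^4 .
\end{aligned}
\]
Minimizing over $A_0$ and $A_2$ gives
\[
 \mathcal W(A)=\tfrac14\ff(c_0^2-c^2)A^2+\big(\Gamma_{\rm per}+\cO(c-c_0)\big)A^4+\cO(A^6),
\]
and this expansion can be differentiated in $A$. The condition
$\mathcal W'(\e)=0$ gives $\ff(c_0^2-c^2)=-8\Gamma_{\rm per}\e^2+\cO(\e^4)$.
Therefore $\mathcal W''(\e)=8\Gamma_{\rm per}\e^2+\cO(\e^4)$.
\end{proof}

\section{Explicit Parameter Values}\label{appB}

\paragraph{Infinite depth.}
The function $\sv^2=k^{-1}+\kappa k+bk^3$ is strictly convex. So for
$\kappa\ge0$ the surface $\fS$ is the line $\kappa+3b=1$. For $\mathsf n=1$,
\eqref{Gamma} gives on this line
\[
 \Gamma=-\frac{88b^2-63b+11}{64(1+8b)} .
\]
For $\kappa\ge0$ this is positive exactly when
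$\kappa<(3\sqrt{97}-13)/176\approx0.094$. At $\kappa=0$ we have $c_0^2=4/3$ and
$D_2=11/3$. Thus
\[
 \Gamma=\tfrac1{12}-\tfrac5{96}-\tfrac1{33}=\tfrac1{1056}\quad(\mathsf n=1),\qquad
 \Gamma=\tfrac1{12}-\tfrac1{33}=\tfrac7{132}\quad(\mathsf n=0).
\]

\paragraph{Finite depth.}
Let $\kappa=0$ and $\tth\ge178$. Put $\rho:=2\tth/\sinh2\tth$ and
$b:=(1-\rho)/(3+\rho)$, so that $\sv'=0$. Write $\sv^2=g(k)\tanh(\tth k)$ with
$g=k^{-1}+bk^3$. Since $|g'|\le kg''$ and $g\le k^2g''$, we have
\[
 (\sv^2)''\ge g''\big(\tanh(\tth k)-8(\tth k+\tth^2k^2)e^{-2\tth k}\big)>0
 \qquad\text{for }k\ge\tfrac1{10}.
\]
For $k\le\frac1{10}$ we have $\sv^2\ge10\tanh(17.8)>9>c_0^2$. Hence $\fp\in\fS$.
The numbers $\ff-1$ and $\frac13-b$ are below $10^{-140}$. For $\mathsf n=1$ it
follows that
\[
 \Big|\Gamma-\Big(\frac1{1056}-\frac1{6\tth-8}\Big)\Big|<10^{-100},
\]
so $\Gamma>0$ because $6\tth-8\ge1060$. For $\mathsf n=0$ the value of $\Gamma$
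is larger. The sign changes near $\tth=177.3$, that is, at a depth of about
$233\,b^{1/4}$, in agreement with the critical depth found in \cite{GP}.

\paragraph{Light plates.}
Let $\tth=\infty$, $\mathsf n=0$ and $\kappa=0$, and choose the unit of length so
that $b=1/3$. Rescale a wave of wavenumber $k$ to wavenumber $1$, and let $c$ be
its rescaled speed. Then \eqref{eff} becomes
\[
 \kappa_{\rm eff}=-\mathsf mkc^2,\qquad b_{\rm eff}=\tfrac13k^4-\iota k^3c^2 .
\]
We impose $\kappa_{\rm eff}+3b_{\rm eff}=1$, which means $\sv'=0$, and
$c=c_\e(\kappa_{\rm eff},b_{\rm eff})$. At $\mathsf m=\iota=\e=0$ these two
equations have the nondegenerate solution $(k,c)=(1,2/\sqrt3)$. By the implicit
function theorem they have a nearby solution for all small
$\mathsf m,\iota,\e>0$. The resulting wave is energetically stable by
Theorem~\ref{thmB}(i), so Theorem~\ref{thmC} applies to it.

\end{document}
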